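# The Lie algebra homology of smooth vector fields without continuity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every degree, the dimension of the ordinary Chevalley–Eilenberg homology of the Lie algebra of smooth vector fields on an $n$-manifold. It is zero in degrees $1,\dots,n$, an explicit finite number in degree $n+1$, and the cardinality of the continuum in every higher degree. For a closed manifold, ordinary cohomology therefore agrees with continuous Gelfand–Fuks cohomology exactly in degrees at most $n+1$.

## 1. Introduction

Let $M$ be a connected, second countable smooth manifold of dimension $n\ge1$, without boundary. We consider three Lie algebras: smooth vector fields $\operatorname{Vect}(M)$, compactly supported vector fields $\operatorname{Vect}_c(M)$, and formal vector fields $W_n=\bigoplus_i\mathbb R[[x_1,\dots,x_n]]\partial_i$.

The homology $H_k(\mathfrak g)$ is computed from the algebraic exterior powers $\Lambda^k_{\mathbb R}\mathfrak g$. Its dual $H^k(\mathfrak g)$ is computed from all alternating multilinear forms, with no continuity assumption.

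### Previous results

The *continuous* cohomology $H^*_{\rm cont}(\operatorname{Vect}M)$ is classical. For closed $M$, Gelfand and Fuks [GF] proved that it is finite-dimensional in each degree. Haefliger [H] and Bott–Segal [BS] identified it with the cohomology of a space of sections.

The problem without continuity has remained open. Tu [T, §20] describes the full cochain complex as "too large for its cohomology to be computable". In the 2026 version of [FKK], Feigin, Kanel-Belov and Khoroshkin write: "The ordinary Lie cohomology of $Vect(X)$ is not known, and we are still far from understanding any such answer". Another version of their paper raises the same issue for $W_n$ and remarks that the answer can be infinite-dimensional.

The best previous results I know are these.

- The vanishing of $H_1$, that is, perfectness, is classical.
- Skryabin [S] determined the universal central extension, hence $H_2$, for a class of Lie algebras of derivations that includes smooth vector fields.
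- Hennion and Kapranov [HK] computed the cohomology of *algebraic* vector fields on a smooth affine variety. It is finite-dimensional in each degree.

I know of no previous computation of $H_k(\operatorname{Vect}M)$ for any $k\ge3$ and any $M$.

### New results

Let $p(\cdot)$ be the partition function, and let $\mathfrak c=2^{\aleph_0}$.

**Theorem A.** *Let $\mathfrak g$ be $\operatorname{Vect}(M)$, $\operatorname{Vect}_c(M)$ or $W_n$. Let $h$ be $\dim H^n_{\rm dR}(M)$, $\dim H^n_{{\rm dR},c}(M)$ or $0$, respectively. Then*

$$
\dim H_k(\mathfrak g)=
\begin{cases}
0,&1\le k\le n,\\
(p(n+1)-1)\,h,&k=n+1,\\
\mathfrak c,&k\ge n+2.
\end{cases}
$$

**Theorem B.** *If $M$ is closed, the map $H^k_{\rm cont}(\operatorname{Vect}M)\to H^k(\operatorname{Vect}M)$ is an isomorphism for $k\le n+1$. For every $k\ge n+2$, its cokernel has dimension $2^{\mathfrak c}$.*

The classes in degrees $k\ge n+2$ are given by explicit cycles. They are detected by cocycles that depend only on Taylor series at one point. In those degrees we do not give a basis of the homology, nor do we decide whether the comparison map is injective.

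### Method

We follow the strategy by which Janssens and Vizman [JV] classified continuous $2$-cocycles on Hamiltonian vector fields. They use perfectness and Peetre's theorem to show that a cocycle is a differential expression, whose only free parameter is a functional on forms modulo exact forms. They keep sums finite on noncompact manifolds by a paving argument from dimension theory.

We make this strategy algebraic and extend it to higher degrees. Section 2 proves a higher form of perfectness. Section 3 replaces Peetre's theorem by the Capelli identity. Section 4 globalizes by paving. In Section 5, replacing smooth forms by Kähler forms produces the discontinuous classes. Section 6 shows that continuity cannot be dropped from the theorem of [JV].

## 2. A higher form of perfectness

Let $V=\langle\partial_1,\dots,\partial_n\rangle$, and let $\mathfrak p=\mathbb R[x]\otimes V$ be the Lie algebra of polynomial vector fields. Its affine subalgebra is $\mathfrak{aff}=V\rtimes\mathfrak{gl}_n$, with $E_{ij}=x_i\partial_j$. In this section the $x_i$ span the standard representation of $\mathfrak{gl}_n$, and $V$ is its dual.

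Let $\mathcal W_a$ be the Weyl algebra generated by $x_i^s,\partial_i^s$, where $1\le i\le n$ and $0\le s<a$. For any left $\mathcal W_a$-module $B$, put $T(B)=B\otimes V^{\otimes a}$. A field $X=\sum X^i\partial_i\in\mathfrak p$ acts on $T(B)$ by the Lie derivative formula

$$
X(f\otimes v_0\otimes\cdots\otimes v_{a-1})
=\sum_{s,i}\Big(X^i(x^s)\partial_i^sf\otimes v_0\otimes\cdots\otimes v_{a-1}
-(v_sX^i)(x^s)f\otimes v_0\otimes\cdots\otimes\partial_i\otimes\cdots\otimes v_{a-1}\Big),
$$

where $\partial_i$ replaces $v_s$. For example, $T(C^\infty(\mathbb R^n)^{\otimes a})=\operatorname{Vect}(\mathbb R^n)^{\otimes a}$.

**Lemma 2.1.** *Let $a\ge1$, $b\ge0$ and $a+b\le n$. For every $\mathcal W_a$-module $B$ and every $\mathfrak{aff}$-subquotient $R$ of $\mathfrak p^{\otimes b}$,*
$$H_*(\mathfrak{aff};R\otimes T(B))=0.$$

*Proof.* Filter $R$ by polynomial degree. Since homology commutes with increasing unions, we may assume that $V$ acts trivially on $R$ and that $R$ is a finite-dimensional $\mathfrak{gl}_n$-submodule of $\mathfrak p^{\otimes b}$.

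Use the variables $y=x^0$ and $z^s=x^s-x^0$ for $1\le s<a$. Translations act on $B$ by the operators $\partial/\partial y_i$. Their Koszul complex is the de Rham complex of $B$ in the variables $y$, tensored with $\Lambda^nV$. By Cartan's formula, linear vector fields in $y$ act trivially on this de Rham cohomology. Hence

$$H_q(V;R\otimes T(B))=B_q\otimes R',\qquad R'=R\otimes V^{\otimes a}\otimes\Lambda^nV,$$

where $B_q$ is a module over the Weyl algebra $\mathcal W_{a-1}$ in the variables $z$. The action of $\mathfrak{gl}_n$ is through the natural homomorphism

$$\rho:U(\mathfrak{gl}_n)\longrightarrow\mathcal W_{a-1}\otimes\operatorname{End}R'.$$

The target of $\rho$ acts faithfully on $\mathbb R[z]\otimes R'$. This $\mathfrak{gl}_n$-module embeds in

$$\mathbb R[x]^{\otimes(a+b-1)}\otimes V^{\otimes(a+b)}\otimes\Lambda^nV.$$

Since $a+b-1<n$, Pieri's rule shows that the highest weights of the first factor have $\lambda_n=0$. All highest weights of the full product therefore satisfy $-(a+b+1)\le\lambda_n\le-1$.

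By the Harish-Chandra isomorphism, there is a central element $\Omega\in U(\mathfrak{gl}_n)$ that acts in highest weight $\lambda$ by

$$\prod_{s=1}^{a+b+1}\prod_{i=1}^n(\lambda_i+n-i+s).$$

The factors with $i=n$ show that $\rho(\Omega)=0$. On the trivial module, $\Omega$ acts by a nonzero scalar. A central element induces the same map on $\operatorname{Tor}^{U(\mathfrak{gl}_n)}_*(\mathbb R,B_q\otimes R')$ through either argument, so these groups vanish. The Hochschild–Serre spectral sequence for the ideal $V$ finishes the proof. ∎

Call a cocycle on $\mathfrak p$ *basic* if it vanishes whenever an argument is affine. By Cartan's formula, a basic cocycle is $\mathfrak{aff}$-invariant.

**Corollary 2.2.** *Let $a\ge1$. If $a+b\le n$, then $H_b(\mathfrak p;T(B))=0$. If $a+b=n+1$, then $H_b(\mathfrak p;T(B))^*$ is the space of basic $b$-cocycles with values in $T(B)^*$.*

*Proof.* The dual of $H_b(\mathfrak p;T(B))$ is $H^b(\mathfrak p;T(B)^*)$. The Hochschild–Serre spectral sequence for the subalgebra $\mathfrak{aff}$ has

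$$E_1^{i,j}=H_j\big(\mathfrak{aff};\Lambda^i(\mathfrak p/\mathfrak{aff})\otimes T(B)\big)^*.$$

This vanishes for $i\le n-a$. In total degree $b=n+1-a$, only the kernel of $d_1$ on $E_1^{b,0}$ remains. That kernel is the space of basic cocycles. ∎

## 3. Locality in the critical degree

A *local form* is an expression $\int_{\mathbb R^n}P(X_0,\dots,X_r)\,dx$, where $P$ is a multilinear differential operator on vector fields with constant coefficients. It is defined when at least one argument has compact support.

Its *symbol* is the polynomial obtained by evaluating $P$ on plane waves $X_s=e^{\langle\xi^s,x\rangle}v_s$ whose momenta satisfy $\sum\xi^s=0$. By Fourier transformation, the following are equivalent:

- the form vanishes on compactly supported fields;
- its symbol vanishes;
- $P$ is a total divergence.

By polynomial approximation, vanishing can also be tested with some, but not all, of the arguments restricted to $\mathfrak p$.

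Let $Z$ be the space of local forms in $n+1$ arguments that are alternating Lie algebra cocycles and vanish whenever an argument is affine. For a $\mathcal W_1$-module $B$, write $\partial B=\sum_i\partial_iB$. Each $P\in Z$ defines a map

$$c_P:\Lambda^n\mathfrak p\otimes T(B)\longrightarrow B/\partial B$$

that vanishes on boundaries.

**Proposition 3.1.** *Let $a\ge1$, $b\ge0$ and $a+b=n+1$, and let $B$ be any $\mathcal W_a$-module.*

1. *If $a\ge2$, then $H_b(\mathfrak p;T(B))=0$.*
2. *The space $Z$ is finite-dimensional, and $O(n)$ acts on it by the determinant. If $a=1$, the maps $c_P$ induce an isomorphism $H_n(\mathfrak p;T(B))\cong Z^*\otimes B/\partial B$.*

*Proof.* By Corollary 2.2, we must classify basic cocycles.

**Setup.** Put $m=a-1$. On $\mathcal M=B^*$, let $\xi_i^s$ and $D_i^s$ be the transposes of $\partial_i^s$ and $x_i^s$, for $0\le s\le m$. They satisfy the Weyl relations, with $D_i^s$ playing the role of $\partial/\partial\xi_i^s$. The $\mathfrak p$-module $\mathcal M\otimes V^{*\otimes a}$ is defined functorially for any module $\mathcal M$ over this Weyl algebra, and we allow that generality.

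Insert formal plane waves with momenta $\xi^{m+1},\dots,\xi^n$ into the $b$ arguments of a cochain. The cochain then becomes a linear map

$$c:V^{\otimes(n+1)}\longrightarrow\mathcal N:=\mathcal M[[\xi^{m+1},\dots,\xi^n]].$$

Translation invariance says that $c$ takes values in

$$\mathcal N_0=\{w\in\mathcal N:(\xi^0+\dots+\xi^n)w=0\}.$$

This is a module over the Weyl algebra generated by $\xi_i^s$ and $\nabla_i^s=D_i^s-D_i^0$, for $1\le s\le n$. On $\mathcal N_0$ we have

$$G_{ji}:=\sum_{s=1}^n\xi_j^s\nabla_i^s=\sum_{s=0}^n\xi_j^sD_i^s+\delta_{ij}.$$

Invariance under linear vector fields therefore reads

$$G_{ji}\,c(v)=c(e_{ji}v)+\delta_{ij}c(v),\qquad e_{ji}\partial_l=\delta_{il}\partial_j.\tag{1}$$

In the rest of this proof, weights refer to the basis $e_{ji}=-E_{ij}$, for which $V$ is the standard representation. Put $\Delta_l=\det(\xi_i^s)_{1\le i,s\le l}$, with $\Delta_0=1$.

**Step 1. If every element of $\mathcal M$ is killed by a power of $\Delta_m$, then every $\mathfrak{aff}$-invariant cochain $c$ is zero.**

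This is trivial for $m=0$. Suppose that $m\ge1$ and $c\ne0$. Let $c_q$ be the lowest nonzero homogeneous part of $c$ in $\xi^{m+1},\dots,\xi^n$, of degree $q$. Its coefficients lie in

$$\mathcal M_0=\ker(\xi^0+\dots+\xi^m),$$

on which $e_{ji}$ acts by $\sum_{s=1}^m\xi_j^s\nabla_i^s$.

Let $S_q$ be the space of homogeneous polynomials of degree $q$ in $\xi^{m+1},\dots,\xi^n$. Invariance under linear fields holds degree by degree, so $c_q$ gives a nonzero equivariant map

$$S_q^*\otimes V^{\otimes(n+1)}\otimes\det\longrightarrow\mathcal M_0.$$

The highest weights of $S_q^*$ have their first $n-b=m$ entries equal to zero. Hence $\mathcal M_0$ contains a highest weight vector $w\ne0$ whose weight satisfies $\lambda_1,\dots,\lambda_m\ge1$.

The Capelli identity [HU] says that $\det(\nabla_i^s)_{1\le i,s\le m}\,\Delta_m$ is the image of a central element of $U(\mathfrak{gl}_m)$. In highest weight $\mu$, this element acts by

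$$\prod_{i=1}^m(\mu_i+m-i+1).$$

If $\Delta_m^jw\ne0$, it is a highest weight vector for $\mathfrak{gl}_m$ with $\mu_i=\lambda_i+j$. The product is then positive, so $\Delta_m^{j+1}w\ne0$. Thus no power of $\Delta_m$ kills $w$, a contradiction.

**Step 2. If $\Delta_m$ is injective on $\mathcal M$, then every invariant cochain comes from local forms.**

As a polynomial in $\xi^{m+1},\dots,\xi^n$, the determinant $\Delta_n$ is homogeneous. For a suitable lexicographic order, its leading term is $\Delta_m\xi_{m+1}^{m+1}\cdots\xi_n^n$. Thus $\Delta_n$ is injective on $\mathcal N$, and $\mathcal N_0$ embeds in the Weyl module $\mathcal N_0[\Delta_n^{-1}]$.

For each map $f:\{0,\dots,n\}\to\{1,\dots,n\}$, put

$$F_f(v_0,\dots,v_n)=\Delta_n\prod_{s=0}^n\langle\xi^{f(s)},v_s\rangle.\tag{2}$$

These polynomials satisfy (1). Over $\mathbb R[\xi^1,\dots,\xi^n,\Delta_n^{-1}]$ they form a basis of the multilinear forms on $V$. So we can write uniquely

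$$c=\sum_fF_fw_f,\qquad w_f\in\mathcal N_0[\Delta_n^{-1}],$$

and (1) gives $G_{ji}w_f=0$. Inverting the matrix $(\xi_j^s)$ gives $\nabla_i^sw_f=0$ for all $i,s$.

A nonzero $w_f$ therefore generates a copy of the simple Weyl module $\mathbb R[\xi^1,\dots,\xi^n]$. This module meets $\mathcal N_0$ nontrivially, so it is contained in $\mathcal N_0$. Hence $w_f\in\mathcal N_0$.

It follows that

$$w_f=\exp\big((\xi^{m+1}+\dots+\xi^n)\cdot D^0\big)w_f^0,$$

where the constant term $w_f^0\in\mathcal M$ solves

$$(\xi^0+\dots+\xi^m)w=0,\qquad(D^s-D^0)w=0\quad(1\le s\le m).\tag{3}$$

Let $\mathcal L$ be the cyclic Weyl module defined by (3). After a linear change of Weyl generators, it is the polynomial representation. It is therefore simple, and its endomorphisms are scalars. It is realized in $(C_c^\infty(\mathbb R^n)^{\otimes a})^*$, with generator

$$u_0\otimes\dots\otimes u_m\longmapsto\int u_0\cdots u_m\,dx.$$

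Linearly independent solutions of (3) generate a direct sum of copies of $\mathcal L$ in $\mathcal M$.

Choose a basis of the span of the $w_f^0$. Then $c$ takes values in the corresponding direct sum of copies of $\mathcal L\otimes V^{*\otimes a}$. Each component is a local form whose symbol is a real linear combination of the $F_f$. If $c$ is a basic cocycle, so is each component.

**Step 3. The cocycle equation for a local form.**

Let $P(X_1,\dots,X_b;Y_0,\dots,Y_m)$ be the symbol of such a component of a basic cocycle. It is divisible by $\Delta_n$, so it vanishes whenever one of its $n+1$ momenta is zero.

Write the symbol of the cocycle equation for plane waves $X_0,\dots,X_b$ with momenta $\eta_0,\dots,\eta_b$, and take $Y_0=u$ constant. Only terms in which $u$ occurs inside a bracket survive. Since $[u,X_i]=\langle\eta_i,u\rangle X_i$, we obtain

$$\sum_{i=0}^b(-1)^i\langle\eta_i,u\rangle\,
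P(X_0,\dots,\widehat{X_i},\dots,X_b;X_i,Y_1,\dots,Y_m)=0.\tag{4}$$

If $a\ge2$, the $b+1\le n$ momenta $\eta_i$ are generically independent. Varying $u$ in (4) gives $P=0$.

If $a=1$, the only generic relation between $\eta_0,\dots,\eta_n$ is $\sum\eta_i=0$. Then (4) says that $(-1)^iP(X_0,\dots,\widehat{X_i},\dots,X_n;X_i)$ is independent of $i$. Thus $P$ is alternating in all its arguments. Its cocycle equation is then the equation for trivial coefficients, so $P\in Z$.

**Conclusion.** Let $a\ge2$. The elements of $B^*$ killed by a power of $\Delta_m$ form a Weyl submodule. By Steps 2 and 3, a basic cocycle vanishes modulo this submodule. By Step 1 it is zero.

Let $a=1$. Then $\Delta_m=1$, and the solutions of (3) in $B^*$ form the space $(B/\partial B)^*$. Steps 2 and 3 identify the basic cocycles with $Z\otimes(B/\partial B)^*$.

Finally, Step 2 applied to $\mathcal M=\mathcal L$ shows that the symbols of $Z$ lie in the span of the $F_f$. This gives finite-dimensionality and the stated action of $O(n)$. ∎

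## 4. Degrees at most $n+1$

### The local computation

A *coordinate algebra* is a commutative $\mathbb R[x]$-algebra $A$, possibly without unit, with two properties:

- it has commuting derivations $\partial_1,\dots,\partial_n$ satisfying $[\partial_i,x_j]=\delta_{ij}$;
- for each finite subset of $A$, some $\chi\in A$ acts as the identity on that subset.

Put $\mathfrak g_A=A\otimes V$, with the usual bracket. Each $P\in Z$ defines a cocycle $c_P:\Lambda^{n+1}\mathfrak g_A\to A/\partial A$.

For a manifold $U$, we also use the completed chain complex $\widehat C_*(U)$. Its $k$-chains are the antisymmetric, compactly supported smooth sections of $TU^{\boxtimes k}$ over $U^k$. Its differential is the continuous extension of the Chevalley–Eilenberg differential.

**Proposition 4.1.** *For every coordinate algebra $A$, we have $H_k(\mathfrak g_A)=0$ for $1\le k\le n$, and the cocycles $c_P$ induce an isomorphism*
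$$H_{n+1}(\mathfrak g_A)\cong Z^*\otimes A/\partial A.$$
*If $x:U\to\mathbb R^n$ is a local diffeomorphism and $A=C_c^\infty(U)$, the same statements hold for $\widehat C_*(U)$.*

*Proof.* Put $C_a=\Lambda^a\mathfrak g_A$, and consider the double complex

$$\mathcal K=\bigoplus_{a\ge1,\ b\ge0}\Lambda^b\mathfrak p\otimes C_a.$$

It is a subcomplex of the chain complex of $\mathfrak p\ltimes\mathfrak g_A$. Each $c_P$ extends to a cocycle on $\mathcal K$, because the coboundary of $P$ is a total divergence.

The $\mathfrak p$-module $C_a$ is a direct summand of $T(A^{\otimes a})$. Filter $\mathcal K$ by $a$. Corollary 2.2 and Proposition 3.1(1) give $H_k(\mathcal K)=0$ for $k\le n$. They also show that the first map in

$$H_n(\mathfrak p;\mathfrak g_A)\longrightarrow H_{n+1}(\mathcal K)\longrightarrow Z^*\otimes A/\partial A$$

is surjective. The composite is an isomorphism by Proposition 3.1(2). Hence both maps are isomorphisms.

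The other spectral sequence has $E^2_{b,a}=H_b(\mathfrak p;H_a(\mathfrak g_A))$, for $a\ge1$. On any given chain, a field $X\in\mathfrak p$ acts as the inner derivation $\chi X$, for a suitable $\chi\in A$. Thus $\mathfrak p$ acts trivially on $H_a(\mathfrak g_A)$.

Consequently, if $H_a(\mathfrak g_A)=0$ for $1\le a<k$, then $H_k(\mathfrak g_A)\cong H_k(\mathcal K)$. Induction on $k$ proves the first assertion.

For completed chains, replace $A^{\otimes a}$ by the $\mathcal W_a$-module $C_c^\infty(U^a)$. The cocycles and Cartan's homotopy formula extend by continuity. Each chain still has compact support, so the same proof applies. ∎

Taking $A=\mathbb R[[x]]$ proves Theorem A for $W_n$ in degrees at most $n+1$.

### Paving

Let $\mathfrak g$ be $\operatorname{Vect}(M)$ or $\operatorname{Vect}_c(M)$. We use the following theorem of Ostrand [O]. Given an open cover of a metric space of dimension at most $n$, and given $\nu\ge n+1$, there are $\nu$ discrete families of open sets refining the cover, such that any $n+1$ of these families together cover the space.

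Apply this to a cover by relatively compact charts, with $\nu=n(n+2)+1$. Let $U_\alpha$ be the union of the $\alpha$-th family. Each $U_\alpha$ has a local diffeomorphism to $\mathbb R^n$. Every point of $M$ lies in all but at most $n$ of the sets $U_\alpha$.

For nonempty $S\subset\{1,\dots,\nu\}$, put $U_S=\bigcap_{\alpha\in S}U_\alpha$. Let $\mathfrak g_S\subset\mathfrak g$ consist of the fields whose support, taken in $M$, lies in $U_S$. Using the coordinates of any $\alpha\in S$, we have $\mathfrak g_S=\mathfrak g_{A_S}$ for a coordinate algebra $A_S$.

We now use a Čech argument of the kind used in [BS]. Choose a partition of unity $(\rho_S)$ subordinate to the sets $U_S$ with $|S|=\nu-n$. For $k\le n+2$, any $k$ such index sets have a common element. Grouping the terms of $(\sum_S\rho_S)^{\otimes k}$ accordingly gives a finite identity

$$1=\sum_\alpha\phi_\alpha\quad\text{in }C^\infty(M)^{\otimes k},$$

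where $\phi_\alpha$ is a sum of tensor products of functions supported in $U_\alpha$.

Multiplication by the $\phi_\alpha$ gives the usual contracting homotopy for the Čech complex

$$\cdots\to\bigoplus_{\alpha<\beta}\mathfrak g_{\alpha\beta}^{\otimes k}\to\bigoplus_\alpha\mathfrak g_\alpha^{\otimes k}\to\mathfrak g^{\otimes k}\to0.$$

Its antisymmetric part is therefore exact for $1\le k\le n+2$. The associated spectral sequence and Proposition 4.1 give $H_k(\mathfrak g)=0$ for $1\le k\le n$, and

$$H_{n+1}(\mathfrak g)=\operatorname{coker}\Big(\bigoplus_{\alpha<\beta}H_{n+1}(\mathfrak g_{\alpha\beta})\to\bigoplus_\alpha H_{n+1}(\mathfrak g_\alpha)\Big).\tag{5}$$

Let $\mathcal H_S$ be the $n$-th de Rham cohomology with the same support condition as $\mathfrak g_S$. Multiplication by $dx_1\wedge\dots\wedge dx_n$ identifies $A_S/\partial A_S$ with $\mathcal H_S$.

**Lemma 4.2.** *The resulting isomorphism $H_{n+1}(\mathfrak g_S)\cong Z^*\otimes\mathcal H_S$ is independent of the coordinates.*

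*Proof.* Fix $\alpha\in S$, and let $O$ range over the $\alpha$-th discrete family. Restriction gives homomorphisms $\mathfrak g_S\to\operatorname{Vect}_c(O\cap U_S)$. It also embeds $\mathcal H_S$ in $\prod_OH_c^n(O\cap U_S)$, because primitives on the separate pieces can be assembled. It therefore suffices to consider compactly supported fields on an open set with two coordinate maps $x,x'$.

Proposition 4.1 is natural for open inclusions. Hence $H_{n+1}$ is spanned by cycles $z$ supported in small $x$-balls on which $x'$ is injective. On such a ball, $x'\circ x^{-1}$ is isotopic through embeddings $\varphi_t$ to a linear isometry.

The derivative of $\varphi_{t*}z$ is a Lie derivative of that cycle. After cutting off the generating field, we see that it is a boundary. Thus $\int P(\varphi_{t*}z)\,dx$ is constant in $t$.

By Proposition 3.1(2), a linear isometry multiplies this integral by its determinant. It changes integration of $n$-forms by the same sign. ∎

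The Mayer–Vietoris sequence for top-degree de Rham cohomology is right exact. So (5) gives

$$H_{n+1}(\operatorname{Vect}M)\cong Z^*\otimes H^n_{\rm dR}(M),\qquad
H_{n+1}(\operatorname{Vect}_cM)\cong Z^*\otimes H^n_{{\rm dR},c}(M).\tag{6}$$

### Comparison with continuous cohomology

Let $M$ be closed. The same functions $\phi_\alpha$ prove Čech exactness for completed chains. By Proposition 4.1, the inclusion $\Lambda^*\operatorname{Vect}(M)\to\widehat C_*(M)$ therefore induces an isomorphism on homology in degrees at most $n+1$.

The continuous cochain complex is the continuous dual of the Fréchet complex $\widehat C_*(M)$. In degrees at most $n+1$ the homology of $\widehat C_*(M)$ is finite-dimensional, so its boundary spaces are closed. The open mapping and Hahn–Banach theorems now give

$$H^k_{\rm cont}(\operatorname{Vect}M)\cong H_k(\widehat C_*(M))^*\cong H^k(\operatorname{Vect}M)\qquad(k\le n+1).\tag{7}$$

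To find $\dim Z$, take $M$ to be the torus $\mathbb T^n$. The theorem of Haefliger and Bott–Segal [H, BS] identifies its Gelfand–Fuks cohomology with the cohomology of $\operatorname{Map}(\mathbb T^n,Y_n)$. Here $Y_n$ is $2n$-connected, and $H^{2n+1}(Y_n;\mathbb R)$ is the space of symmetric polynomials of degree $n+1$ in $n$ variables; see [F, §2.2] and [HK, Introduction]. That space has dimension $p(n+1)-1$.

By obstruction theory, the mapping space is $n$-connected, with $\pi_{n+1}=\pi_{2n+1}(Y_n)$. The Hurewicz theorem, together with (6) and (7), gives

$$\dim Z=p(n+1)-1.$$

This proves Theorems A and B in degrees at most $n+1$.

## 5. Degrees at least $n+2$

Fix $k=n+r$ with $r\ge2$. We construct a cocycle on $W_n$, evaluate it on explicit compactly supported cycles, and prove that continuum many of the values are independent.

### The cocycle

Let $K$ be the fraction field of $\mathbb R[[x]]$. Let $\Omega^*=\Omega^*_{K/\mathbb R}$ be its algebra of Kähler forms. Put

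$$N=\Omega^1_{K/\mathbb R(x)}=\Omega^1/\langle dx_1,\dots,dx_n\rangle,$$

and let $\delta:K\to N$ be the universal $\mathbb R(x)$-linear derivation.

The Lie derivatives along the $\partial_i$ make $N$ a left module over the ring of differential operators $\mathcal D=K[\partial_1,\dots,\partial_n]$. They commute with $\delta$. Tensor and exterior powers of $N$ are taken over $K$, and are $\mathcal D$-modules by the Leibniz rule.

The map $X\mapsto d\operatorname{div}X$ is a $1$-cocycle on $W_n$ with values in $\Omega^1$. Its $k$-th cup power, divided by $k!$, is the $\Omega^k$-valued cocycle

$$\Theta(X_1,\dots,X_k)=d\operatorname{div}X_1\wedge\dots\wedge d\operatorname{div}X_k.$$

This is a Kähler analogue of the variations of characteristic classes in [GFF]. With ordinary forms it would vanish, since $k>n$.

Let $\iota_j$ be contraction with $\partial_j$. Define $\pi:\Omega^k\to\Lambda^rN$ by applying $\iota_n\cdots\iota_1$ and then reducing modulo the $dx_i$. The Cartan identities give

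$$L_{f\partial_j}\omega=fL_{\partial_j}\omega+df\wedge\iota_j\omega
=L_{\partial_j}(f\omega)-\iota_j(df\wedge\omega).$$

Since $\iota_n\cdots\iota_1\iota_j=0$, it follows that $\pi(L_{f\partial_j}\omega)=\partial_j(f\pi\omega)$. Therefore

$$\overline\Theta=[\pi\Theta]:\Lambda^kW_n\longrightarrow\Lambda^rN\Big/\sum_i\partial_i\Lambda^rN\tag{8}$$

is a cocycle with trivial coefficients.

### The cycles

Let $A$ be the algebra of smooth functions on a chart centred at a point of $M$. Write $u'=\partial_1u$.

In the ring $A^{\otimes k}$, let $u_{[i]}$ denote $u$ placed in slot $i$. Put $t_i=(x_1)_{[i]}$, and let $\partial_{[i]}$ act as $\partial_1$ in slot $i$. Call $G\in A^{\otimes k}$ *quasi-invariant* if

$$(\partial_{[a]}-\partial_{[b]})G\in(t_a-t_b)A^{\otimes k}\qquad\text{for all }a\ne b.$$

These elements form a subring. For polynomials in $t$, this is a condition of Chalykh and Veselov [CV].

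Define

$$\Lambda(f_1\otimes\dots\otimes f_k)=f_1\partial_1\wedge\dots\wedge f_k\partial_1.$$

If $G$ is quasi-invariant, then $\Lambda(G)$ is a cycle. Indeed, the $(a,b)$ term of its boundary is obtained from $(\partial_{[b]}-\partial_{[a]})G$ by multiplying slots $a$ and $b$, and this kills $t_a-t_b$.

We need two kinds of quasi-invariants. The first is the polynomial of Felder and Veselov [FV]:

$$F=\int_{t_1}^{t_2}\prod_{i=1}^k(s-t_i)\,ds.$$

It is quasi-invariant because $\partial_{[a]}F=-\int_{t_1}^{t_2}\prod_{i\ne a}(s-t_i)\,ds$.

The second turns an arbitrary function into a quasi-invariant. For fixed $i$, let $e_j$ be the $j$-th elementary symmetric polynomial in the $k-1$ variables $y_b=t_b-t_i$, $b\ne i$. Set

$$T_i(u)=\sum_{j=0}^{k-1}\frac{(k-j)!}{k!}\,e_j\,u^{(j)}_{[i]}.$$

**Lemma 5.1.** *The element $T_i(u)$ is quasi-invariant.*

*Proof.* For a pair of indices different from $i$, use the symmetry of $e_j$. For the pair $(i,b)$, we have

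$$(\partial_{[i]}-\partial_{[b]})e_j=-(k-j)e_{j-1}-\frac{\partial e_j}{\partial y_b}
\equiv-(k-j+1)e_{j-1}\pmod{y_b}.$$

Modulo $y_b$, the sum $(\partial_{[i]}-\partial_{[b]})T_i(u)$ therefore telescopes to $e_{k-1}u^{(k)}_{[i]}/k!$. This is divisible by $y_b$. ∎

It follows that

$$z(u_1,\dots,u_k)=\Lambda\Big(F\prod_{i=1}^kT_i(u_i)\Big)\tag{9}$$

is a cycle. In each term, slot $i$ is a multiple of a derivative of $u_i$. If the $u_i$ have compact support in the chart, then (9) is a cycle of $\operatorname{Vect}_c(M)$.

**Lemma 5.2.** *After taking Taylor series at the origin,*

$$\Theta(z(u_1,\dots,u_k))=(-1)^{k+1}dx_1\wedge d(u_1u_2)\wedge du_3\wedge\dots\wedge du_k.$$

*Proof.* Let $J$ be the ideal generated by the differences $t_a-t_b$. The polynomial $F$ is translation invariant and homogeneous of degree $k+1$, so $F\in J^{k+1}$. Also, $T_i(u)\equiv u_{[i]}\pmod J$.

Direct differentiation gives

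$$\partial_{[3]}\cdots\partial_{[k]}F=\frac{(-1)^{k+1}}6(t_2-t_1)^3,\qquad
\partial_{[1]}\cdots\partial_{[k]}F=(-1)^k(t_2-t_1).$$

Hence

$$\partial_{[1]}\cdots\partial_{[k]}\Big(F\prod_iT_i(u_i)\Big)
\equiv(-1)^k(t_2-t_1)\,u_1\otimes\dots\otimes u_k\pmod{J^2}.$$

To obtain $\Theta(z)$, apply the map $w(f_1\otimes\dots\otimes f_k)=df_1\wedge\dots\wedge df_k$ to the left side.

Since $dx_1\wedge dx_1=0$, the value of $w$ on $g(t)\,f_1\otimes\dots\otimes f_k$ depends on the polynomial $g$ only through its values and first derivatives on the diagonal. Thus $w(J^2)=0$. Finally,

$$w\big((t_2-t_1)\,u_1\otimes\dots\otimes u_k\big)
=-dx_1\wedge(u_2\,du_1+u_1\,du_2)\wedge du_3\wedge\dots\wedge du_k.\qquad∎$$

Let $v_1,\dots,v_r\in\mathbb R[[x]]$. By Borel's theorem, choose compactly supported functions $u_1,\dots,u_k$ whose Taylor series are

$$1,\ x_2,\dots,x_n,\ v_1,\dots,v_r.$$

Lemma 5.2 gives

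$$\overline\Theta(z)=(-1)^{k+1}[\delta v_1\wedge\dots\wedge\delta v_r].\tag{10}$$

### Independence of the values

Choose $\mathfrak c$ power series $v_\alpha$ whose coefficients, taken all together, are algebraically independent over $\mathbb Q$.

**Lemma 5.3.** *The elements $\partial^\mu\delta v_\alpha\in N$ are linearly independent over $K$.*

*Proof.* In characteristic zero, it suffices to prove that the $\partial^\mu v_\alpha$ are algebraically independent over $\mathbb R(x)$. Suppose that finitely many of the $v_\alpha$ satisfy a polynomial relation

$$G(x,(\partial^\mu v_\alpha))=0.$$

Let $k_0$ be the field generated over $\mathbb Q$ by the coefficients of $G$. Let $B_l$ be the set of Taylor coefficients of order less than $l$ of the series involved.

The transcendence degree of $k_0(B_l)$ over $\mathbb Q(B_l)$ is finite and nonincreasing in $l$. Choose $l$ after it has stabilized. The remaining Taylor coefficients are then algebraically independent over $k_0(B_l)$, so the relation persists when they are replaced by arbitrary real numbers.

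In particular, the relation holds for all tuples of polynomials with the prescribed coefficients of order less than $l$. Such tuples have arbitrary finite jets at every point other than the origin. Hence $G=0$. ∎

**Lemma 5.4.** *For $r\ge2$, the classes of the tensors $\delta v_{\alpha_1}\otimes\dots\otimes\delta v_{\alpha_r}$ are linearly independent over $\mathbb R$ in $N^{\otimes r}/\sum_i\partial_iN^{\otimes r}$.*

*Proof.* By Lemma 5.3, the $\delta v_\alpha$ are independent over $\mathcal D$. So are the tensors

$$w_\beta=\delta v_{\beta_2}\otimes\dots\otimes\delta v_{\beta_r}\in N^{\otimes(r-1)}.$$

Indeed, the tensor $(\partial^\mu\delta v_{\beta_2})\otimes\delta v_{\beta_3}\otimes\dots\otimes\delta v_{\beta_r}$ occurs in the Leibniz expansion of $\partial^{\mu'}w_\gamma$ only when $(\mu',\gamma)=(\mu,\beta)$.

The ring $\mathcal D$ is a Noetherian domain, so it has an Ore division ring of fractions $Q$. Elements that are independent over $\mathcal D$ remain independent after tensoring with $Q$. For any fixed $\alpha,\beta$, we can therefore choose $\mathcal D$-linear maps

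$$\varphi:N\to Q,\qquad\psi:N^{\otimes(r-1)}\to Q$$

that send $\delta v_\alpha$ and $w_\beta$ to $1$ and all other members of the respective families to $0$.

The formal adjoint, given by $f^*=f$ and $\partial_i^*=-\partial_i$, extends to an anti-involution of $Q$. Define

$$\ell(a\otimes b)=\varphi(a)^*\psi(b).$$

This is well defined on $N\otimes_KN^{\otimes(r-1)}$ because $f^*=f$. It vanishes on $\partial_ia\otimes b+a\otimes\partial_ib$ because $\partial_i^*=-\partial_i$. It takes the value $1$ on $\delta v_\alpha\otimes w_\beta$ and $0$ on all the other tensors in the statement. ∎

### End of the proofs

Antisymmetrization embeds $\Lambda^rN$ in $N^{\otimes r}$ as a $\mathcal D$-module. By Lemma 5.4, the values (10), for distinct $r$-element subsets of $\{v_\alpha\}$, are linearly independent.

The cocycle (8) vanishes on boundaries. Hence the composite

$$H_k(\operatorname{Vect}_cM)\longrightarrow H_k(\operatorname{Vect}M)\longrightarrow H_k(W_n)$$

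has rank at least $\mathfrak c$. Each of the three chain complexes has cardinality $\mathfrak c$, so all three homology groups have dimension exactly $\mathfrak c$. This completes Theorem A.

The dual of a real vector space of dimension $\mathfrak c$ has dimension $2^{\mathfrak c}$. For closed $M$, continuous cohomology is finite-dimensional in each degree [GF]. Together with (7), this completes Theorem B. ∎

## 6. Hamiltonian vector fields

For a closed connected symplectic manifold $M$, [JV] proves that $H^2_{\rm cont}(\mathfrak{ham}(M))\cong H^1_{\rm dR}(M)$. In contrast with Theorem B, continuity matters here already in degree two.

**Proposition 6.1.** *For every symplectic manifold $M$ of positive dimension, $\dim H_2(\mathfrak{ham}(M))=\mathfrak c$.*

*Proof.* Work in a Darboux chart, where $\{f,g\}=X_fg=\sum\omega^{ij}\partial_if\,\partial_jg$ with constant $\omega^{ij}$. Take Taylor series at the origin, and let vector fields act on $N$ through $\mathcal D$. Then

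$$\delta\{f,g\}=X_f\delta g-X_g\delta f.$$

Hamiltonian fields are divergence free, so they act trivially on $\Lambda^2N/\sum_i\partial_i\Lambda^2N$. Since $\delta$ kills constants,

$$c(X_f,X_g)=[\delta f\wedge\delta g]$$

is a well-defined $2$-cocycle with trivial coefficients.

On tensors of two functions, put

$$y_i=x_i\otimes1-1\otimes x_i,\qquad d_i=\tfrac12(\partial_i\otimes1-1\otimes\partial_i),\qquad s_i=\partial_i\otimes1+1\otimes\partial_i.$$

The Poisson bracket is the operator $\sum\omega^{ij}d_is_j$ followed by multiplication. The $s_j$ commute with the $y_i$ and $d_i$, and

$$d_i\Big(1-\sum_jy_jd_j\Big)=-\sum_jy_jd_id_j.$$

Multiplication kills the image of each $y_j$. Thus, for compactly supported $u,v$, the tensor $(1-\sum_jy_jd_j)(u\otimes v)$ defines a $2$-cycle.

Since $\delta$ is $\mathbb R(x)$-linear, the value of $c$ on this cycle is $[\delta u\wedge\delta v]$. Borel's theorem and Lemma 5.4 give $\mathfrak c$ independent classes. Cardinality gives the upper bound. ∎

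## References

- **[BS]** R. Bott, G. Segal, *The cohomology of the vector fields on a manifold*, Topology 16 (1977).
- **[CV]** O. Chalykh, A. Veselov, *Commutative rings of partial differential operators and Lie algebras*, Comm. Math. Phys. 126 (1990).
- **[F]** D. B. Fuks, *Cohomology of Infinite-Dimensional Lie Algebras*, Consultants Bureau, 1986.
- **[FKK]** B. Feigin, A. Kanel-Belov, A. Khoroshkin, *On Noetherianity of tensor modules and homology of subalgebras of vector fields*, arXiv:2211.08510.
- **[FV]** G. Felder, A. Veselov, *Action of Coxeter groups on m-harmonic polynomials and Knizhnik–Zamolodchikov equations*, Moscow Math. J. 3 (2003).
- **[GF]** I. M. Gelfand, D. B. Fuks, *Cohomologies of the Lie algebra of tangent vector fields of a smooth manifold, I, II*, Funct. Anal. Appl. 3 (1969) and 4 (1970).
- **[GFF]** I. M. Gelfand, B. L. Feigin, D. B. Fuks, *Cohomologies of the Lie algebra of formal vector fields with coefficients in its adjoint space and variations of characteristic classes of foliations*, Funct. Anal. Appl. 8 (1974).
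- **[H]** A. Haefliger, *Sur la cohomologie de l'algèbre de Lie des champs de vecteurs*, Ann. Sci. École Norm. Sup. 9 (1976).
- **[HK]** B. Hennion, M. Kapranov, *Gelfand–Fuchs cohomology in algebraic geometry and factorization algebras*, arXiv:1811.05032.
- **[HU]** R. Howe, T. Umeda, *The Capelli identity, the double commutant theorem, and multiplicity-free actions*, Math. Ann. 290 (1991).
- **[JV]** B. Janssens, C. Vizman, *Universal central extension of the Lie algebra of Hamiltonian vector fields*, Int. Math. Res. Not. 2016, no. 16, 4996–5047; arXiv:1506.00692.
- **[O]** P. Ostrand, *Dimension of metric spaces and Hilbert's problem 13*, Bull. Amer. Math. Soc. 71 (1965).
- **[S]** S. Skryabin, *Degree one cohomology for the Lie algebras of derivations*, Lobachevskii J. Math. 14 (2004).
- **[T]** L. W. Tu, *The life and works of Raoul Bott*, arXiv:math/0201027.
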